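\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Global Relaxation and Dense Orbits for Euler Flows]{Global Relaxation and Generic Dense Orbits for Two-Dimensional Euler Flows with Dihedral Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Euler equation for bounded vorticity in a sector of angle $\pi/m$, $m\geq3$, or equivalently for odd $m$-fold symmetric vorticity on the plane. No scale invariance is assumed. We prove that the jump profile $\sgn(\sin m\theta)$ attracts every integrable perturbation of itself whose vorticity is bounded by $1+\varepsilon_0$, where $\varepsilon_0>0$ depends only on $m$. The perturbation need not be small or continuous. If it has a finite first moment, the velocity converges uniformly at an exponential rate independent of the data, and all Sobolev seminorms of order in $(0,1]$ grow exponentially unless the perturbation vanishes. On the whole unit ball of $L^\infty$ the behavior is the opposite. The flow is topologically mixing, has dense periodic orbits and infinite entropy, and a generic orbit is dense in $L^2_\loc$, even for generic $C^\infty$ data. In this phase space, therefore, the analogue of \v Sver\'ak's conjecture on generic loss of compactness holds, and the analogue of Shnirelman's conjecture on compact limiting orbits fails generically.
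\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and the equation}

In terms of its vorticity, a planar ideal flow satisfies
\begin{equation}\label{eq:euler}
 \partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad \nabla^\perp=(-\partial_2,\partial_1).
\end{equation}
By Yudovich's theorem \cite{Yudovich}, this equation defines a global flow on bounded vorticities in a smooth bounded domain. Two conjectures describe its expected long-time behavior. According to \v Sver\'ak \cite{Sverak}, a generic orbit is not precompact in $L^2$. According to Shnirelman \cite{Shnirelman}, every weak infinite-time limit generates an orbit that is precompact in $L^2$. Drivas and Elgindi discuss both in \cite{DE}, where they also ask for a bounded vorticity that is not a long-time limit \cite[Problem~4]{DE}.

Small-scale creation is known in many particular configurations \cite{KS,Zlatos,CZ}, including domains with corners \cite{IMY}, and generic growth of Sobolev norms was proved by Alazard and Said \cite{AS}. Asymptotic stability is much rarer. Inviscid damping holds for small Gevrey perturbations of monotone shear flows \cite{BM,IJ,MZ}. At Yudovich regularity, Guo and Luo proved that small perturbations of certain shear flows in unbounded domains relax by escaping to infinity \cite{GL1,GL2}.

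A theory for large data is available in the scale-invariant class. Elgindi and Jeong \cite{EJ} showed that \eqref{eq:euler} is well posed for bounded $m$-fold symmetric vorticity on $\R^2$ when $m\geq3$. For $\omega=g(t,\theta)$ it then reduces to an equation on the circle. Relaxation of regulated profiles to jump profiles was proved by Said, Elgindi and Murray for $m\geq4$ \cite{EMS}. Cao, Fan and Qin \cite{CFQ} treated $m=3$, showing that every nonconstant smooth profile has two-sided gradient growth and that its weak limits generate compact orbits. In the other direction, Suleiman \cite{Suleiman} constructed for $m\geq4$ a non-regulated odd profile whose orbit is dense among the bounded odd profiles of a prescribed sign. All of these results rest on the one-dimensional reduction.

In this paper we study relaxation, small-scale creation and compactness of orbits for the full two-dimensional equation, in the odd part of the Elgindi--Jeong class. Fix an integer $m\geq3$, identify $\R^2$ with $\mathbb C$, and set
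\[
 \alpha=\frac\pi m,\qquad S=\{re^{i\theta}:r>0,\ 0<\theta<\alpha\}.
\]
We identify a function on $S$ with its extension to $\R^2$ that is odd across every ray $\theta=k\alpha$. This extension is $m$-fold symmetric. We use the following result.

\medskip
\noindent\textbf{Theorem} (Elgindi--Jeong \cite[Section~2]{EJ}). \emph{For every $m$-fold symmetric $\omega_0\in L^\infty(\R^2)$ there is a unique global, bounded, $m$-fold symmetric weak solution of \eqref{eq:euler}. Here $u$ is the unique $m$-fold symmetric, divergence-free field with curl $\omega$ and $|u(x)|\leq C|x|$.}
\medskip

The velocity is locally log-Lipschitz, so the vorticity is transported by an area-preserving flow. Uniqueness preserves oddness. Hence the solution restricts to a solution in $S$ with impermeable walls
\[
 \Gamma_0=\{\theta=0\},\qquad \Gamma_1=\{\theta=\alpha\}.
\]
Let $\sigma$ be the reflection in the bisector of $S$. The map
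\begin{equation}\label{eq:reverse}
 \omega(t,x)\longmapsto\omega(-t,\sigma x)
\end{equation}
sends solutions to solutions. Thus solutions are complete, and we write $\omega(t)=S_t\omega_0$ for $t\in\R$.

The Dirichlet Green function of $-\Delta$ in $S$, and the velocity induced by $f\in L^\infty(S)$, are
\begin{equation}\label{eq:green}
 G(x,y)=\frac1{2\pi}\log\left|\frac{x^m-\bar y^m}{x^m-y^m}\right|,\qquad
 u[f]=-\nabla^\perp\int_SG(\cdot,y)f(y)\dd y.
\end{equation}
The distances to $\Gamma_0$ and $\Gamma_1$ are the linear functions
\[
 a(x)=x_2,\qquad b(x)=x_1\sin\alpha-x_2\cos\alpha,
\]
and $\sigma$ exchanges them. Put
\[
 Q_R=\{x\in S:a(x)<R,\ b(x)<R\},\qquad I(f)=\int_S|f|\,a\dd x.
\]
Convergence in $L^p_\loc$ means convergence in $L^p(Q_R)$ for every $R$.

The steady state $\omega\equiv1$ in $S$ is the jump profile $\sgn(\sin m\theta)$ on the plane, the $m$-fold analogue of the Bahouri--Chemin cross \cite{BC}. Its velocity $u_*=u[1]=-\nabla^\perp(ab)/(2\cos\alpha)$ satisfies
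\begin{equation}\label{eq:linear}
 u_*\cdot\nabla a=-\lambda a,\qquad u_*\cdot\nabla b=\lambda b,\qquad \lambda:=\tfrac12\tan\alpha.
\end{equation}
So fluid enters along $\Gamma_1$ and leaves along $\Gamma_0$. Unless stated otherwise, constants depend only on $m$.

\subsection{Main results}

The first theorem is an asymptotic stability result for large data.

\begin{thm}\label{thm:relax}
There are $\varepsilon_0,c_0,C>0$ with the following property. Suppose that
\begin{equation}\label{eq:data}
 \|\omega_0\|_{L^\infty(S)}\leq1+\varepsilon_0,\qquad \omega_0-1\in L^1(S).
\end{equation}
Then, as $t\to\pm\infty$,
\begin{equation}\label{eq:relax}
 \|u(t)-u_*\|_{L^\infty(S)}\longrightarrow0,\qquad \omega(t)\longrightarrow1\quad\text{in }L^1_\loc.
\end{equation}
If in addition $I_0:=I(\omega_0-1)<\infty$, then for $t\geq0$
\begin{equation}\label{eq:rate}
 I(\omega(t)-1)\leq I_0e^{-c_0t},\qquad
 \|u(t)-u_*\|_{L^\infty(S)}\leq CI_0^{1/3}e^{-c_0t/3}.
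\end{equation}
The same estimates hold backward in time with the weight $b$ in place of $a$.
\end{thm}

For example, one may reverse the sign of the vorticity on any bounded measurable set, however large. The rate $c_0$ does not depend on that set. There are also smooth data on $\R^2$ that satisfy the hypotheses, such as $\Theta(e^{|x|^2}\im x^m)$ with $\Theta$ smooth, odd, nondecreasing and equal to $1$ on $[1,\infty)$. Their solutions converge to the discontinuous profile $\sgn(\sin m\theta)$. We know of no earlier asymptotic stability theorem for the full equation that requires neither smallness nor regularity of the perturbation.

For $0<s<1$, let $[f]_{s,p}$ be the Gagliardo seminorm of $W^{s,p}(S)$, or the H\"older seminorm if $p=\infty$. Let $[f]_{1,p}=\|\nabla f\|_{L^p(S)}$, understood as the total variation if $p=1$. The value $+\infty$ is allowed.

\begin{thm}\label{thm:growth}
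Let $\omega_0\not\equiv1$ satisfy \eqref{eq:data}, and let $0<s\leq1$ and $1\leq p\leq\infty$. Then $[\omega(t)]_{s,p}\to\infty$ as $t\to\pm\infty$. If $\int_S|x||\omega_0-1|\dd x<\infty$, there is $c=c(\omega_0,s,p)>0$ such that
\[
 [\omega(t)]_{s,p}\geq c\,e^{c_0s|t|}\qquad(t\in\R).
\]
\end{thm}

The case $s=p=1$ gives exponential growth of perimeter for patch-type data. For scale-invariant flows, by contrast, the angular total variation is conserved.

We now drop the integrability assumption and consider the invariant ball
\[
 X=\{\omega\in L^\infty(S):\|\omega\|_\infty\leq1\}.
\]
The next theorem says that, in any bounded region, a solution can pass through an arbitrary sequence of states.

\begin{thm}\label{thm:prescribe}
There are $T_0,c,C>0$ such that, for every $R>0$, $T\geq T_0$ and every sequence $(A_k)_{k\in\Z}$ in $X$, some complete solution $\omega(t)\in X$ satisfies
\begin{equation}\label{eq:prescribe}
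 \bigl|\{x\in Q_R:\omega(kT,x)\neq A_k(x)\}\bigr|\leq CR^2e^{-cT}\qquad(k\in\Z).
\end{equation}
The solution can be chosen to have either one of the following additional properties.
\begin{enumerate}[label=(\alph*)]
\item If $A_{k+p}=A_k$ for all $k$, then $\omega$ has period $pT$.
\item $\omega(0)=A_0$ almost everywhere in $Q_R$.
\end{enumerate}
\end{thm}

We use three complete metrizable spaces. The space $X_s$ is $X$ with the topology of $L^2_\loc$, which on $X$ agrees with that of $L^1_\loc$. The compact space $X_w$ is $X$ with the weak-* topology. The space $X^\infty$ consists of those elements of $X$ whose odd extension belongs to $C^\infty(\R^2)$, with the topology of locally uniform convergence of all derivatives. Let $\Omega^s_\pm(\omega_0)$ and $\Omega^w_\pm(\omega_0)$ be the sets of limit points of $S_t\omega_0$ as $t\to\pm\infty$ in $X_s$ and in $X_w$, respectively.

\begin{thm}\label{thm:mixing}
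The Euler flow on $X$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item It is topologically mixing on $X_s$ and on $X_w$: if $U,V$ are nonempty and open, then $S_TU\cap V\neq\varnothing$ for all large $T$. Nonstationary periodic orbits are dense.
\item The equalities $\Omega^s_+(\omega_0)=\Omega^s_-(\omega_0)=X$ hold on a residual subset of $X_s$ and on a residual subset of $X^\infty$. The equalities $\Omega^w_+(\omega_0)=\Omega^w_-(\omega_0)=X$ hold on a residual subset of $X_w$.
\item The map $S_1$ has infinite topological entropy on $X_w$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:conj}
For generic $\omega_0$ in any of the spaces $X_s$, $X_w$, $X^\infty$, neither half-orbit is precompact in $L^2(Q_1)$, and $\omega_0$ has weak infinite-time limits whose orbits are not precompact in $L^2(Q_1)$. Moreover, every element of $X$ is an infinite-time limit of a solution with $C^\infty$ initial data in $X$.
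\end{cor}

\begin{proof}
Suppose that $\Omega^w_\pm(\omega_0)=X$. If a half-orbit were precompact in $L^2(Q_1)$, its weak limits there would be strong limits. The unit ball of $L^\infty(Q_1)$ would then be compact in $L^2(Q_1)$, which is false. Since $\omega_0\in\Omega^w_\pm(\omega_0)$, the datum itself is a limit with a non-precompact orbit. The last assertion is contained in Theorem~\ref{thm:mixing}(ii).
\end{proof}

Thus in $X$ the analogue of \v Sver\'ak's conjecture is true, that of Shnirelman's conjecture is generically false, and no state is excluded as a limit. Smoothness does not restore relaxation, as it does in the scale-invariant class \cite{EMS,CFQ}. On the dense subset of $X$ covered by Theorem~\ref{thm:relax}, on the other hand, every orbit converges to a single steady state.

The proofs use the reflection symmetry and the exchange of fluid with infinity in an essential way. They do not decide the two conjectures on a compact domain, where these were originally posed, or in the class with rotational symmetry alone.

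\subsection{Key ideas of the proof}

Iftimie, Sideris and Gamblin \cite{ISG} observed that the center of mass of a nonnegative vorticity in a quadrant moves monotonically. In our setting the vorticity changes sign and its moments are infinite. We consider instead the defect $n=1-\omega$, which is transported and takes values in $[0,2]$ when $\omega\in X$. Its first moment satisfies
\begin{equation}\label{eq:key}
 \frac{\dd}{\dd t}\int_Sn\,a\dd x=-\frac{\sin\alpha}2\int_{\Gamma_1}\bigl(|u_*|^2-|u|^2\bigr)\dd s.
\end{equation}
The Poisson kernel is positive, so among all $\omega\in X$ the constant $1$ produces the largest speed at every point of the wall. The right-hand side therefore has a sign, whatever the size of $n$. A scaling argument shows that it controls the moment itself, and exponential decay follows. The part of $\omega$ outside $[-1,1]$ is handled perturbatively with a weighted $L^1$ norm, in the spirit of \cite{GL1}.

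For Theorem~\ref{thm:prescribe}, the picture is the one used on the circle in \cite{Suleiman}: future states are stored near the incoming wall. We do not superpose backward solutions, since this would require stability estimates over long times for rough flows. Instead, we assign the vorticity of each particle according to its position at the times $kT$, and close the resulting loop with the Schauder--Tychonoff theorem. Only particles that enter and leave on schedule receive a nonzero defect. This makes the a priori bounds automatic. Afterwards \eqref{eq:key} shows that all but an exponentially small set of particles are on schedule. The use of a flow that flushes a region goes back to Coron's work on controllability \cite{Coron}; here no control is applied.

\bigskip

Section~\ref{sec:flow} collects estimates for the velocity and the flow. Section~\ref{sec:relax} establishes the monotonicity and proves Theorems~\ref{thm:relax} and~\ref{thm:growth}. Theorems~\ref{thm:prescribe} and~\ref{thm:mixing} are proved in Section~\ref{sec:dense}.

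\section{Velocity estimates and the flow}\label{sec:flow}

This section contains the kernel bounds and the continuity properties used in the rest of the paper.

\subsection{Bounds for the Green function}

\begin{lem}\label{lem:kernel}
For distinct $x,y\in S$,
\begin{equation}\label{eq:kernel}
 |\nabla_xG(x,y)|\leq C\min\left\{\frac1{|x-y|},\frac{a(y)}{|x-y|^2}\right\},\qquad
 |\partial_{x_1}G(x,y)|\leq C\frac{a(x)a(y)}{|x-y|^3}.
\end{equation}
If $|y|\geq2|x|$, then also $|\nabla_xG(x,y)|\leq C|x|^{m-1}|y|^{-m}$.
\end{lem}

\begin{proof}
Differentiating \eqref{eq:green} gives
\begin{equation}\label{eq:gradG}
 |\nabla_xG(x,y)|=\frac m\pi\,\frac{|x|^{m-1}\im y^m}{|x^m-y^m|\,|x^m-\bar y^m|}.
\end{equation}
For $1\leq k<m$, the angle between $x$ and $e^{2ik\alpha}y$ is at least $\alpha$. Factoring $x^m-y^m$, we get
\[
 |x^m-y^m|\geq c|x-y|(|x|+|y|)^{m-1}.
\]
Since $x^m$ and $y^m$ lie in the upper half-plane, $|x^m-\bar y^m|\geq\max\{|x^m-y^m|,\im y^m\}$. Also $\im y^m\leq m|y|^{m-1}a(y)$. These inequalities give all the bounds on $|\nabla_xG|$.

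For the tangential derivative, let $O$ be the orbit of $y$ under the group generated by the reflections in the walls. Formula \eqref{eq:green} defines $G(\cdot,y)$ on $\R^2\setminus O$ as a harmonic function that is odd under these reflections. Hence
\[
 |\nabla_xG(x',y)|\leq Ca(y)\dist(x',O)^{-2}\qquad(x'\in\R^2\setminus O).
\]
For $x\in S$ we have $\dist(x,O)=|x-y|=:r$. Interior estimates give $|\nabla^2_xG(\cdot,y)|\leq Ca(y)r^{-3}$ on $B(x,r/4)$. If $a(x)<r/4$, integrate this bound vertically from $(x_1,0)$, where $\partial_{x_1}G=0$. If $a(x)\geq r/4$, use the first bound in \eqref{eq:kernel}.
\end{proof}

Let $|f|\leq3$. Split the integral defining $u[f](x)$ at $|x-y|=\rho$ and optimize in $\rho$. Then \eqref{eq:kernel} yields
\begin{equation}\label{eq:vel}
 \|u[f]\|_\infty\leq C\|f\|_1^{1/2},\qquad \|u[f]\|_\infty\leq CI(f)^{1/3}.
\end{equation}
If $f$ vanishes outside a set $Z$, it also yields
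\begin{equation}\label{eq:far}
 |u[f](x)|\leq C\|f\|_1/\dist(x,Z).
\end{equation}
Since $m\geq3$, the function $\nabla_xG(x,\cdot)$ is integrable and $|u[f](x)|\leq C|x|$. Thus $u[f]$ is the Elgindi--Jeong velocity of the odd extension of $f$. By interior estimates for the Poisson equation on $\R^2$, it is log-Lipschitz on bounded sets, uniformly in $f$. The formula for $u_*$ follows because $ab/(2\cos\alpha)$ vanishes on $\partial S$, has Laplacian $-1$, and grows more slowly than $|x|^m$.

\subsection{Flow continuity}

Let $f$ be measurable on $\R\times S$ with $|f|\leq3$. The field $u[f(t)]$ generates area-preserving homeomorphisms $\Phi^f_{t,s}$ of $S$, which send the position of a particle at time $s$ to its position at time $t$.

\begin{lem}\label{lem:flow}
Suppose that $|f_j|\leq3$ and $f_j\to f$ weak-* in $L^\infty(\R\times S)$. Then $\Phi^{f_j}_{t,s}(x)\to\Phi^f_{t,s}(x)$ uniformly on bounded sets of $(t,s,x)$. If $h_j$ is bounded in $L^\infty(S)$ and converges to $h$ weak-* (respectively in $L^1_\loc$), then $h_j\circ\Phi^{f_j}_{t,s}\to h\circ\Phi^f_{t,s}$ in the same sense. Moreover, each $S_t$ is continuous on $X_w$ and on $X_s$.
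\end{lem}

\begin{proof}
The linear growth and log-Lipschitz bounds make the flows bounded and equicontinuous on bounded sets. For a fixed point $x$ and a bounded time interval $J$,
\[
 \int_Ju[f_j(t)](x)\dd t\longrightarrow\int_Ju[f(t)](x)\dd t,
\]
because $\nabla_xG(x,\cdot)\in L^1(S)$. The fields are equicontinuous in $x$. Approximating a trajectory by a step function, we see that every limit of the flows solves the ordinary differential equation for $u[f]$. That equation has unique solutions, so the flows converge.

For weak-* convergence of the compositions, test against a continuous compactly supported function and change variables. For strong convergence, approximate $h$ locally in $L^1$ by continuous functions and use preservation of area.

Finally, let $\omega_0^j\to\omega_0$ in $X_w$. Along any subsequence on which the solutions converge weak-* to some $f$, the preceding assertions give $f(t)=\omega_0\circ\Phi^f_{0,t}$. So $f$ solves \eqref{eq:euler}, and $f(t)=S_t\omega_0$ by uniqueness. Continuity in both topologies follows.
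\end{proof}

\section{Monotonicity and relaxation}\label{sec:relax}

We first prove an inequality at a fixed time, Proposition~\ref{prop:main}. We then apply it along the flow to obtain Theorems~\ref{thm:relax} and~\ref{thm:growth}.

\subsection{The wall identity}

By \eqref{eq:gradG}, the Poisson kernel of $S$ on $\Gamma_1$ is
\begin{equation}\label{eq:poisson}
 P(s,y):=-\partial_\nu G(se^{i\alpha},y)=\frac m\pi\,\frac{s^{m-1}\im y^m}{|s^m+y^m|^2}>0,
\end{equation}
where $\nu=(-\sin\alpha,\cos\alpha)$ is the outer normal. We need three identities:
\begin{gather}
 \int_SP(s,y)\dd y=\lambda s,\qquad
 \int_0^\infty P(s,y)\,s\dd s=\frac{a(y)}{\sin\alpha},\label{eq:Pint}\\
 (\partial_{x_1}+\partial_{y_1})G(x,y)=\sin\alpha\int_0^\infty P(s,x)P(s,y)\dd s.\label{eq:hadamard}
\end{gather}
The first computes the normal derivative of $ab/(2\cos\alpha)$. In the second, both sides are harmonic, grow at most linearly and have the same boundary values.

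Identity \eqref{eq:hadamard} is Hadamard's variational formula for a translation. To verify it, fix $y\in S$. The logarithmic singularity cancels on the left, so the left-hand side is harmonic in $x$, bounded, and continuous on $\overline S$. For $x\in\partial S$ the term $\partial_{y_1}G$ vanishes. The term $\partial_{x_1}G$ vanishes on $\Gamma_0$ and equals $P(s,y)\sin\alpha$ at $se^{i\alpha}$. The Poisson formula now gives \eqref{eq:hadamard}.

\begin{lem}\label{lem:wall}
Let $0\leq n\leq2$, $n\in L^1(S)$ and $I(n)<\infty$. Set $f(s)=\int_SP(s,y)n(y)\dd y$. Then $0\leq f(s)\leq2\lambda s$ and
\begin{equation}\label{eq:wall}
 \int_Sn\,u[1-n]\cdot\nabla a\dd x=-\frac{\sin\alpha}2\int_0^\infty f(s)\bigl(2\lambda s-f(s)\bigr)\dd s.
\end{equation}
\end{lem}

\begin{proof}
The bounds on $f$ follow from \eqref{eq:Pint}, which also gives $I(n)=\sin\alpha\int_0^\infty f(s)s\dd s$. By \eqref{eq:green} and \eqref{eq:linear}, the left-hand side of \eqref{eq:wall} equals
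\[
 -\lambda I(n)+\iint n(x)n(y)\,\partial_{x_1}G(x,y)\dd x\dd y.
\]
The double integral converges absolutely, since $n\in L^1\cap L^\infty$. Symmetrize it in $x$ and $y$. By \eqref{eq:hadamard}, it equals $\frac12\sin\alpha\int_0^\infty f^2\dd s$.
\end{proof}

On $\Gamma_1$ we have $|u_*|=\lambda s$ and $|u[1-n]|=|\lambda s-f|$. Thus \eqref{eq:wall} is the identity \eqref{eq:key}.

\subsection{Coercivity}

The integrand in \eqref{eq:wall} degenerates where $f$ approaches $2\lambda s$. The next lemma shows that this cannot happen on most of the weighted mass.

\begin{lem}\label{lem:coercive}
Under the assumptions of Lemma~\ref{lem:wall},
\[
 \int_Sn\,u[1-n]\cdot\nabla a\dd x\leq-cI(n).
\]
\end{lem}

\begin{proof}
Both sides are multiplied by $\rho^3$ when $n$ is replaced by $n(\cdot/\rho)$. We may therefore assume $I(n)=1$. By \eqref{eq:vel}, $f\leq\|u[n]\|_\infty\leq C_0$. Put $s_0=C_0/\lambda$. The integrand in \eqref{eq:wall} is nonnegative, and $2\lambda s-f\geq\lambda s$ for $s\geq s_0$. Hence
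\[
 \int_0^\infty f(2\lambda s-f)\dd s\geq\lambda\int_Sn\,k\dd y,\qquad
 k(y):=\int_{s_0}^\infty P(s,y)s\dd s.
\]
The function $k$ depends only on $m$ and is positive in $S$. For $|y|\geq2s_0$, \eqref{eq:poisson} and \eqref{eq:Pint} give
\[
 \frac{a(y)}{\sin\alpha}-k(y)=\int_0^{s_0}P(s,y)s\dd s\leq Ca(y)|y|^{-m-1}.
\]
So the sets $E_\delta=\{y\in S:k(y)<\delta a(y)\}$, $0<\delta\leq\frac12$, lie in a fixed bounded set. They decrease to the empty set as $\delta\to0$. Fix $\delta$ with $\int_{E_\delta}a\leq\frac14$. Since $n\leq2$,
\[
 \int_Sn\,k\geq\delta\int_{S\setminus E_\delta}n\,a\geq\frac\delta2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:main}
There are $\varepsilon_0\in(0,1)$ and $c_0>0$ such that
\begin{equation}\label{eq:main}
 \int_S|w|\,u[1+w]\cdot\nabla a\dd x\leq-c_0I(w)
\end{equation}
whenever $w\in L^1(S)$, $I(w)<\infty$ and $|1+w|\leq1+\varepsilon_0$.
\end{prop}

\begin{proof}
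Let $\omega'$ be the truncation of $1+w$ to $[-1,1]$. Set $n=1-\omega'$ and $e=1+w-\omega'$. Then
\[
 0\leq n\leq2,\qquad|e|\leq\varepsilon_0,\qquad w=e-n,\qquad|w|=n+|e|.
\]
The left-hand side of \eqref{eq:main} equals
\[
 \int n\,u[1-n]\cdot\nabla a-\lambda I(e)+\int n\,u[e]\cdot\nabla a+\int|e|\,u[w]\cdot\nabla a.
\]
By Lemma~\ref{lem:coercive}, the first two terms add up to at most $-cI(w)$. By Lemma~\ref{lem:kernel}, the last two are bounded by
\[
 C\iint|w(x)||e(y)|\,\kappa(x,y)\dd x\dd y,\qquad
 \kappa(x,y):=\min\left\{\frac1{|x-y|},\frac{a(x)a(y)}{|x-y|^3}\right\},
\]
where we used that $\kappa$ is symmetric.

Let $\Lambda\geq2$. First fix $x$, and integrate $\kappa$ in $y$ over the strip $a(y)\leq\Lambda a(x)$. The part $|x-y|\leq2\Lambda a(x)$ contributes at most $C\Lambda a(x)$. The rest contributes at most
\[
 Ca(x)\bigl(\Lambda a(x)\bigr)^2\int_{\Lambda a(x)}^\infty r^{-3}\dd r\leq Ca(x).
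\]
Next fix $y$, and integrate in $x$ over $a(x)<a(y)/\Lambda$. There $|x-y|\geq a(y)/2$ and $\kappa\leq\Lambda^{-1}a(y)^2|x-y|^{-3}$, so the integral is at most $Ca(y)/\Lambda$. Since $|e|\leq\varepsilon_0$ and $|w|\leq3$, we obtain
\[
 \iint|w(x)||e(y)|\,\kappa\dd x\dd y\leq C\varepsilon_0\Lambda I(w)+C\Lambda^{-1}I(e).
\]
Take $\Lambda=\varepsilon_0^{-1/2}$ and then $\varepsilon_0$ small.
\end{proof}

\subsection{Relaxation and small-scale creation}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
By \eqref{eq:reverse}, it is enough to treat positive times. Put $w=\omega-1$ and $v=u[w]=u-u_*$. The function $w$ is transported, so $M:=\|w(t)\|_1$ is constant; we may assume $M>0$. By \eqref{eq:vel}, we can fix $L=CM^{1/2}\geq M^{1/2}$ with $\|v(t)\|_\infty\leq\lambda L/2$ for all $t$. Along every trajectory,
\begin{equation}\label{eq:adot}
 \dot a=-\lambda a+v\cdot\nabla a.
\end{equation}

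Suppose first that $I_0<\infty$. By \eqref{eq:adot}, the function $I(w(t))=\int|w_0|\,a\circ\Phi_{t,0}$ is finite and may be differentiated under the integral sign. Proposition~\ref{prop:main} gives
\[
 \frac{\dd}{\dd t}I(w)=\int_S|w|\,u\cdot\nabla a\dd x\leq-c_0I(w).
\]
Together with \eqref{eq:vel}, this proves \eqref{eq:rate}.

In the general case we truncate the weight. Set
\[
 w'=w\one_{\{a<L\}},\qquad w''=w-w',\qquad J(t)=\int_S|w|\min\{a,L\}\dd x.
\]
By \eqref{eq:adot}, $\dot a\leq-\lambda a/2$ whenever $a\geq L$. So every particle enters $\{a<L\}$ and stays there, and $\int_0^\infty\one_{\{a\geq L\}}a^{-1}\dd t\leq2/(\lambda L)$ along its trajectory. Integrating over particles, we get
\begin{equation}\label{eq:outer}
 \|w''(t)\|_1\longrightarrow0,\qquad\int_0^\infty\!\!\int_S\frac{|w''|}a\dd x\dd t\leq\frac{2M}{\lambda L}.
\end{equation}
If $a(y)\geq L$, then
\[
 \int_S|w'(x)||\nabla_xG(x,y)|\dd x\leq\frac{CL^2}{a(y)}.
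\]
Indeed, for $a(y)\leq2L$ the integral is at most $CM^{1/2}$, and for $a(y)>2L$ we have $|x-y|\geq a(y)/2$ on the support of $w'$. Write $u=u[1+w']+u[w'']$ and apply Proposition~\ref{prop:main} to $w'$. For almost every $t$,
\[
 \frac{\dd J}{\dd t}=\int_S|w'|\,u\cdot\nabla a\dd x\leq-c_0I(w')+CL^2\int_S\frac{|w''|}a\dd x.
\]
Since $0\leq J\leq LM$, it follows from \eqref{eq:outer} that $\int_0^\infty I(w')\dd t<\infty$. Now \eqref{eq:vel} gives
\begin{equation}\label{eq:vsplit}
 \|v(t)\|_\infty\leq CI(w'(t))^{1/3}+C\|w''(t)\|_1^{1/2}.
\end{equation}
The first term on the right belongs to $L^3(0,\infty)$ and the second tends to zero. Duhamel's formula in \eqref{eq:adot} shows that $a\to0$ along every trajectory. By dominated convergence,
\begin{equation}\label{eq:Jzero}
 J(t)\longrightarrow0.
\end{equation}
As $I(w')\leq J$, \eqref{eq:vsplit} gives $\|v(t)\|_\infty\to0$. Since $w$ is bounded, \eqref{eq:Jzero} also gives $w(t)\to0$ in $L^1_\loc$.
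\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Again we consider $t\geq0$, and we keep the notation above. Choose $\delta>0$ such that $\mu:=|\{|w_0|>\delta\}|>0$. Suppose that $\eta>0$ satisfies
\begin{equation}\label{eq:thin}
 \bigl|\{|w(t)|>\delta/2\}\cap\{a\geq\eta\}\bigr|\leq\mu/2.
\end{equation}
If $h\in S$ and $a(h)\geq\eta$, translation by $h$ maps $S$ into $S\cap\{a\geq\eta\}$. Since $|\{|w(t)|>\delta\}|=\mu$, there is a set of measure at least $\mu/2$ on which $|w(t,x)|>\delta$ and $|w(t,x+h)|\leq\delta/2$. Therefore
\begin{equation}\label{eq:shift}
 \|\omega(t,\cdot+h)-\omega(t)\|_{L^p(S)}\geq\frac\delta2\min\{1,\mu/2\}.
\end{equation}
If $s=1$ or $p=\infty$, the left-hand side is at most $|h|^s[\omega(t)]_{s,p}$, and we take $h$ on the bisector with $a(h)=\eta$. Otherwise, we integrate the $p$th power of \eqref{eq:shift} against $|h|^{-2-sp}\dd h$ over $S\cap\{a\geq\eta\}$. In both cases
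\[
 [\omega(t)]_{s,p}\geq c(\omega_0,s,p)\,\eta^{-s}.
\]
By Chebyshev's inequality, \eqref{eq:thin} holds with $\eta=4J(t)/(\delta\mu)$ once this number is less than $L$. If $I_0<\infty$, it holds for all $t\geq0$ with $\eta=4I(w(t))/(\delta\mu)$. The two assertions now follow from \eqref{eq:Jzero} and \eqref{eq:rate}.
\end{proof}

\section{Prescribed states and dense orbits}\label{sec:dense}

We prove Theorem~\ref{thm:prescribe} in Subsections~\ref{ss:sep} and~\ref{ss:fix}, and deduce Theorem~\ref{thm:mixing} in Subsection~\ref{ss:mix}.

\subsection{Separation of trajectories}\label{ss:sep}

Fix $R>0$ and $T$ with $e^{\lambda T/4}\geq6$. Set
\[
 t_k=kT,\qquad\tau=T/4,\qquad L=KR,
\]
where $K\geq1$ will be chosen depending only on $m$. Define
\[
 \mathcal K=\bigl\{n\in L^\infty(\R\times S):0\leq n\leq2,\ \|u[n(t)]\|_\infty\leq\lambda L/2\text{ for a.e. }t\bigr\}.
\]
This set is nonempty and convex. It is weak-* compact, because the time averages of $u[n(t)](x)$ are weak-* continuous in $n$ for each $x$.

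For $n\in\mathcal K$, let $\Phi$ be the flow of $u[1-n]$. By \eqref{eq:linear}, its trajectories satisfy
\begin{equation}\label{eq:block}
 |\dot a+\lambda a|\leq\lambda L/2,\qquad|\dot b-\lambda b|\leq\lambda L/2.
\end{equation}
A trajectory that lies in $Q_R$ at time $t_k$ therefore has $a<L$ for $t\geq t_k$ and $b<L$ for $t\leq t_k$. Moreover,
\begin{equation}\label{eq:upper}
 b\leq\tfrac32Le^{\lambda(t-t_k)_+},\qquad a\leq\tfrac32Le^{\lambda(t_k-t)_+}\qquad(t\in\R).
\end{equation}
We call such a trajectory \emph{$k$-admissible} if in addition $b\geq L$ at time $t_k+\tau$ and $a\geq L$ at time $t_k-\tau$. In that case \eqref{eq:block} gives
\begin{equation}\label{eq:lower}
 b\geq\tfrac12Le^{\lambda(t-t_k-\tau)}\quad(t\geq t_k+\tau),\qquad
 a\geq\tfrac12Le^{\lambda(t_k-\tau-t)}\quad(t\leq t_k-\tau).
\end{equation}

\begin{lem}\label{lem:sep}
Let $x(\cdot)$ be a trajectory with $x(t_k)\in Q_R$, and let $y(\cdot)$ be $j$-admissible with $j\neq k$. If $|t-t_k|\leq|t-t_j|$, then
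\[
 |x(t)-y(t)|\geq\tfrac14Le^{\lambda|j-k|T/4}.
\]
\end{lem}

\begin{proof}
Suppose that $d=k-j>0$. The assumption on $t$ gives $t-t_j\geq(t-t_k)_++dT/2$. By \eqref{eq:upper} and \eqref{eq:lower},
\[
 b(y(t))-b(x(t))\geq\tfrac12Le^{\lambda(t-t_k)_+}\bigl(e^{\lambda dT/4}-3\bigr)\geq\tfrac14Le^{\lambda dT/4}.
\]
Since $|\nabla b|=1$, this is the claim. If $j>k$, use $a$ in place of $b$.
\end{proof}

\subsection{The fixed point}\label{ss:fix}

\begin{proof}[Proof of Theorem~\ref{thm:prescribe}]
\emph{Step 1: the map.} Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,L]$ and to $1$ on $[2L,\infty)$. Given $n\in\mathcal K$ with flow $\Phi$, define
\[
 \gamma_k=\chi\bigl(b\circ\Phi_{t_k+\tau,t_k}\bigr)\,\chi\bigl(a\circ\Phi_{t_k-\tau,t_k}\bigr),\qquad
 n_k(t)=\bigl[(1-A_k)\one_{Q_R}\gamma_k\bigr]\circ\Phi_{t_k,t}.
\]
To obtain property (b), we also put
\[
 n_*(t)=\bigl[(1-A_0)\one_{Q_R}(1-\gamma_0)\bigr]\circ\Phi_{0,t}.
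\]
To obtain property (a), we put $n_*=0$ and restrict $\mathcal K$ to its compact convex subset of $pT$-periodic elements. In both cases let
\[
 \mathcal Tn=n_*+\sum_{k\in\Z}n_k.
\]
Each term has $L^1(S)$ norm at most $CR^2$. The function $n_k(t)$ vanishes outside the bounded set $Z_k(t)$ of positions of $k$-admissible trajectories. By \eqref{eq:lower}, only finitely many terms are nonzero on a bounded subset of $\R\times S$, uniformly in $n\in\mathcal K$.

\emph{Step 2: existence of a fixed point.} Apply Lemma~\ref{lem:sep}, with the roles of $j$ and $k$ exchanged if necessary. It gives
\begin{equation}\label{eq:Zsep}
 \dist(Z_j(t),Z_k(t))\geq\tfrac14L\,6^{|j-k|}\qquad(j\neq k).
\end{equation}
The same lemma at $t=0$ shows that no trajectory starting in $Q_R$ at time $0$ is $j$-admissible for $j\neq0$. Since $0\leq n_0+n_*\leq2$, it follows that $0\leq\mathcal Tn\leq2$.

Given $t$ and $x$, choose $k$ for which $Z_k(t)$ is nearest to $x$. By \eqref{eq:Zsep}, $\dist(x,Z_j(t))\geq\frac18L\,6^{|j-k|}$ for $j\neq k$. Use \eqref{eq:vel} for $n_k$ and $n_*$, and \eqref{eq:far} for the other terms. This gives
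\[
 |u[\mathcal Tn(t)](x)|\leq CR+C\sum_{j\neq k}\frac{R^2}{L\,6^{|j-k|}}\leq C_1R,
\]
with $C_1$ independent of $K\geq1$. Fix $K=\max\{1,2C_1/\lambda\}$. Then $\mathcal T$ maps $\mathcal K$ into itself. In case (a) it also preserves periodicity, since then $\Phi_{t+pT,s+pT}=\Phi_{t,s}$.

By Lemma~\ref{lem:flow} and local finiteness of the sum, $\mathcal T$ is weak-* continuous. The Schauder--Tychonoff theorem provides $n\in\mathcal K$ with $\mathcal Tn=n$. Now $\mathcal Tn$ is transported by the flow of $u[1-n]$. Hence $\omega=1-\mathcal Tn$ is a complete solution of \eqref{eq:euler} with values in $X$.

\emph{Step 3: the cutoffs act only on a small set.} We claim that, for this solution,
\begin{equation}\label{eq:Ek}
 |E_k|\leq CR^2e^{-cT},\qquad E_k:=\{x\in Q_R:\gamma_k(x)<1\}.
\end{equation}
Below, $c>0$ may decrease from line to line. We prove the claim first for $k=0$, and then by the same argument for $k\neq0$. Put $\tilde n=n_0+n_*$ if $k=0$, and $\tilde n=n_k$ otherwise.

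Let $x(\cdot)$ be any trajectory with $x(t_k)\in Q_R$, and let $|t-t_k|\leq\tau$. By Lemma~\ref{lem:sep} and \eqref{eq:far},
\[
 \sum_{j\neq k}\bigl|u[n_j(t)](x(t))\bigr|\leq CRe^{-\lambda T/4}.
\]
If $k\neq0$, we already know \eqref{eq:Ek} for $E_0$, so \eqref{eq:vel} gives $\|u[n_*]\|_\infty\leq C|E_0|^{1/2}\leq CRe^{-cT}$. In either case,
\begin{equation}\label{eq:ext}
 \bigl|u[n(t)-\tilde n(t)](x(t))\bigr|\leq CRe^{-cT}.
\end{equation}

The function $\tilde n$ is carried by trajectories of this kind. It takes values in $[0,2]$ and satisfies $\|\tilde n\|_1\leq CR^2$ and $I(\tilde n(t_k))\leq CR^3$. By Proposition~\ref{prop:main} and \eqref{eq:ext},
\[
 \frac{\dd}{\dd t}I(\tilde n)=\int_S\tilde n\,\bigl(u[1-\tilde n]-u[n-\tilde n]\bigr)\cdot\nabla a\dd x\leq-c_0I(\tilde n)+CR^3e^{-cT}
\]
on $[t_k,t_k+\tau]$. Thus $I(\tilde n)\leq CR^3e^{-cT}$ on $[t_k+\tau/2,t_k+\tau]$. On this interval, \eqref{eq:vel} and \eqref{eq:ext} show that every trajectory $x(\cdot)$ as above satisfies
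\[
 \dot a\leq-\lambda a+CRe^{-cT}.
\]
Since $a<L$ at time $t_k+\tau/2$, we conclude that $a(x(t_k+\tau))\leq CRe^{-cT}$.

The trajectories with $b(x(t_k+\tau))<2L$ are therefore contained, at that time, in a parallelogram of area at most $CR^2e^{-cT}$. The flow preserves area, so the same bound holds for their positions at time $t_k$. By the symmetry \eqref{eq:reverse}, the same argument applies on $[t_k-\tau,t_k]$ with $a$ and $b$ exchanged. It bounds the set of points for which $a(x(t_k-\tau))<2L$. These two sets cover $E_k$, which proves \eqref{eq:Ek}.

\emph{Step 4: conclusion.} By Lemma~\ref{lem:sep}, $n_j(t_k)$ vanishes on $Q_R$ for $j\neq k$. Hence
\[
 1-\omega(t_k)=(1-A_k)\gamma_k+n_*(t_k)\quad\text{on }Q_R.
\]
So $\omega(t_k)=A_k$ on $Q_R$ outside $E_k\cup\Phi_{t_k,0}(E_0)$, and \eqref{eq:prescribe} follows from \eqref{eq:Ek}. In case (b), the right-hand side equals $1-A_0$ when $k=0$. In case (a), $\omega$ is periodic by construction.
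\end{proof}

\subsection{Mixing, generic orbits and entropy}\label{ss:mix}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
(i) Open subsets of $X_w$ are open in $X_s$, so it suffices to consider $X_s$. Choose $A\in U$ and $B\in V$. There are $R,\eta>0$ such that $U$ contains every element of $X$ that agrees with $A$ on $Q_R$ outside a set of measure $\eta$, and likewise for $V$ and $B$. Apply Theorem~\ref{thm:prescribe} with $A_0=A$ and $A_1=B$. For every large $T$ we get $\omega(0)\in U$ and $\omega(T)\in V$.

For periodic orbits, use property (a) with $p=2$ and $A_0=A$. Take for $A_1$ one of the constants $\pm1$ that differs from $A$ on at least half of $Q_R$. For large $T$ the solution starts in $U$, and \eqref{eq:prescribe} shows that $\omega(T)\neq\omega(0)$.

(ii) Let $V\subset X_s$ be nonempty and open, and let $N\in\mathbb N$. By Lemma~\ref{lem:flow} and (i), the set
\[
 O_{V,N}=\{\omega_0\in X:S_t\omega_0\in V\text{ for some }t>N\}
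\]
is open and dense in $X_s$. If $V$ is open in $X_w$, then $O_{V,N}$ is open and dense in $X_w$.

The set $O_{V,N}\cap X^\infty$ is open in $X^\infty$. To see that it is dense, fix $A\in X^\infty$ and $\rho>0$. Apply Theorem~\ref{thm:prescribe}(b) as in (i), with $R$ so large that also $Q_R\supset S\cap B(0,2\rho)$. This gives $\omega_0\in O_{V,N}$ with $\omega_0=A$ on $B(0,2\rho)$. Let $\zeta\in C_c^\infty(B(0,2\rho))$ be radial, with $0\leq\zeta\leq1$ and $\zeta=1$ on $B(0,\rho)$. Let $\varphi_\delta$ be a nonnegative radial mollifier. Using odd extensions, set
\[
 \omega_0^\delta=\zeta A+(1-\zeta)(\varphi_\delta*\omega_0).
\]
Then $\omega_0^\delta\in X^\infty$, it equals $A$ on $B(0,\rho)$, and it tends to $\omega_0$ in $X_s$ as $\delta\to0$. So $\omega_0^\delta\in O_{V,N}$ for small $\delta$. Since $\rho$ is arbitrary, density follows.

Intersecting over $N$ and over a countable base of sets $V$ proves the assertions for $\Omega^s_+$ and $\Omega^w_+$. The map $\omega\mapsto\omega\circ\sigma$ is a homeomorphism of each of the three spaces and conjugates $S_t$ to $S_{-t}$. This gives the assertions for negative time.

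(iii) Take $R=1$, and fix an integer $T\geq T_0$ for which the right-hand side of \eqref{eq:prescribe} is at most $|Q_1|/16$. Divide $Q_1$ into $N$ measurable cells $D_1,\dots,D_N$ of equal area. The seminorm
\[
 |f|_N=\sum_{i=1}^N\Bigl|\int_{D_i}f\dd x\Bigr|
\]
is weak-* continuous. By Hoeffding's inequality and a greedy choice, there is a family $\mathcal A\subset X$ of at least $e^{N/8}$ functions, equal to $\pm1$ on each cell, any two of which differ on at least $N/4$ cells. Their mutual distances in $|\cdot|_N$ are at least $|Q_1|/2$.

Apply Theorem~\ref{thm:prescribe} to each word $(A_0,\dots,A_{\ell-1})\in\mathcal A^\ell$, extended arbitrarily to a sequence indexed by $\Z$. The resulting solutions satisfy $|\omega(kT)-A_k|_N\leq|Q_1|/8$. Hence the solutions attached to two different words are at distance at least $|Q_1|/4$ in $|\cdot|_N$ at one of the times $0,T,\dots,(\ell-1)T$. Since $X_w$ is compact, they are separated in a metric of $X_w$ by an amount independent of $\ell$. The topological entropy of $S_T=S_1^T$ is therefore at least $N/8$. As $T$ does not depend on $N$, the entropy of $S_1$ is infinite.
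\end{proof}

\end{document}
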